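\documentclass[a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Cov}{Cov}

\title{Sharp partial regularity for almost minimizers of the perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Almost minimizers, Reifenberg flatness, singular set, chord-arc surfaces}
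\subjclass[2020]{49Q05; 49Q20; 28A75}

\begin{document}

\begin{abstract}
We study sets which minimize the perimeter in balls of radius $r$ up to an error $\Lambda r^{n-1}$, with $\Lambda$ small. They are $C\sqrt\Lambda$-Reifenberg flat outside a closed singular set. This set has Minkowski dimension strictly below $n-3$ for anisotropic perimeters, and at most $n-8+C\Lambda$ for the Euclidean one. The order $\sqrt\Lambda$ is optimal, and so is the correction of order $\Lambda$ when $n\ge9$. For $n=8$ the singular set is discrete. We also show that for $n\ge3$ the regular part may have no bi-Lipschitz chart anywhere, even when its normal has vanishing mean oscillation.
\end{abstract}

\maketitle

\section{Introduction}
This paper determines how the regularity of an almost minimizer of the perimeter depends on the size of a scale invariant error term. Let $\Phi$ be a uniformly elliptic and regular anisotropy (Definition \ref{def:anis}), and let $P_\Phi$ be the corresponding perimeter. Following Goldman, Novaga and Ruffini \cite{GNR}, we call a set $E\subset\R^n$ of locally finite perimeter a $(\Lambda,r_0)$-minimizer if
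\begin{equation}\label{eq:min}
P_\Phi(E,B_r(x))\le P_\Phi(F,B_r(x))+\Lambda r^{n-1}\qquad\text{whenever } E\Delta F\Subset B_r(x),\ r\le r_0 .
\end{equation}
The main theorem of \cite{GNR} says that, for $\Lambda$ below an unspecified threshold $\eps(\delta)$, such a set is $\delta$-Reifenberg flat away from an $\HH^{n-3}$-null set. Our first result sharpens both conclusions. We write $\Sigma(E)$ for the singular set (Definition \ref{def:sing}) and $\N(A,r)$ for the largest cardinality of an $r$-separated subset of $A$. Constants are called universal if they depend only on $n$ and on the ellipticity of $\Phi$, and $\ell$ is the Lipschitz constant of $\Phi$ in the space variable.

\begin{theorem}\label{theo:main}
There are universal $\eps,\gamma,C>0$ such that for every $(\Lambda,r_0)$-minimizer $E$ with $0<\Lambda\le\eps$, the set $\Sigma(E)$ is closed and the following hold.
\begin{itemize}
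\item[(i)] $E$ is $C\sqrt\Lambda$-Reifenberg flat in a ball around each point of $\partial E\setminus\Sigma(E)$.
\item[(ii)] $\Sigma(E)=\emptyset$ if $n\le3$. If $n\ge4$, then for $x\in\R^n$ and $0<r\le R\le\min(r_0,\eps/\ell)$,
\[
\N(\Sigma(E)\cap B_R(x),r)\le C(R/r)^{n-3-\gamma}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The order $\sqrt\Lambda$ is optimal. By \eqref{eq:calib} below, the wedge $\{x_n<\delta|x_1|\}$ is a $(C\delta^2,\infty)$-minimizer of the Euclidean perimeter. For a small $c>0$, it is not $c\delta$-flat at any point of its $(n-2)$-dimensional edge.
\end{remark}

For the Euclidean perimeter $P$ we find the sharp size of the singular set in every dimension. Given a nondecreasing function $\omega$ on $(0,r_0]$, we say that $E$ is an $\omega$-minimizer if it is an $(\omega(r),r)$-minimizer of $P$ for all $r\le r_0$. Condition \eqref{eq:min} is the case $\omega\equiv\Lambda$.

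\begin{theorem}\label{theo:sing}
There are $\eps,c,C>0$, depending only on $n$, with the following properties. Let $0<\Lambda\le\eps$.
\begin{itemize}
\item[(i)] The singular set of a $(\Lambda,r_0)$-minimizer of $P$ is empty if $n\le7$ and locally finite if $n=8$.
\item[(ii)] If $n\ge8$ and $E$ is an $\omega$-minimizer with $\omega\le\Lambda$, then for $x\in\R^n$ and $0<r\le R\le r_0$,
\begin{equation}\label{eq:packing}
\N(\Sigma(E)\cap B_R(x),r)\le C\Big(\frac Rr\Big)^{n-8}\exp\Big(C\int_r^R\omega(s)\frac{ds}s\Big).
\end{equation}
In particular, bounded subsets of $\Sigma(E)$ have upper Minkowski dimension at most $n-8+C\Lambda$.
\item[(iii)] If $n\ge9$, there is a $(\Lambda,\infty)$-minimizer of $P$ whose singular set has Hausdorff dimension at least $n-8+c\Lambda$.
\end{itemize}
\end{theorem}

The bound $\dim_{\HH}\Sigma(E)\le n-8$ is classical when $\omega$ is a positive power of $r$, see \cite{Tam,Maggi}. Ambrosio and Paolini \cite{AmPa} proved it for every rate tending to zero. By (iii), it does not survive for small constant rates (compare \cite[Remark 1.2]{GNR}). For almost minimizers with a decaying error, the Minkowski dimension was estimated by Focardi, Marchese and Spadaro \cite{FMS}. For $\omega=0$, \eqref{eq:packing} is the Minkowski bound of Naber and Valtorta \cite{NV}. We obtain a short proof of that bound, though not of their rectifiability theorem. We also see that the bound, and hence the local finiteness of $\HH^{n-8}$ on $\Sigma(E)$, persists as soon as $\int_0\omega(s)\,ds/s<\infty$.

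By Reifenberg's theorem, $\partial E\setminus\Sigma(E)$ has bi-H\"older charts. For $n=2$ and rates tending to zero, bi-Lipschitz charts were obtained in \cite{AmPa}. Our last result shows that this fails in all higher dimensions, and that enlarging the singular set does not help.

\begin{theorem}\label{theo:bilip}
Let $n\ge3$ and $\Lambda>0$. There is an $\omega$-minimizer $E\subset\R^n$ with $r_0=\infty$, $\omega\le\Lambda$, $\omega(0^+)=0$, $\partial E\neq\emptyset$ and $\Sigma(E)=\emptyset$, such that no nonempty relatively open subset of $\partial E$ is bi-Lipschitz equivalent to an open subset of $\R^{n-1}$.
\end{theorem}

The boundary we construct is Ahlfors regular and Reifenberg flat, and its normal is in VMO with arbitrarily small BMO norm. It is therefore a chord-arc surface with small, and even vanishing, constant. Whether such surfaces have bi-Lipschitz parametrizations is a question going back to Semmes \cite{Sem}; see \cite{Toro} for a positive result under a square Dini condition. Theorem \ref{theo:bilip} answers it in the negative, and we know of no earlier answer. The closest work is that of Bishop \cite{Bis}, who found an Ahlfors regular, linearly locally connected surface in $\R^3$ which is not bi-Lipschitz equivalent to the plane.

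\subsubsection*{Comments on the proofs}
Theorem \ref{theo:main} is a fairly direct refinement of \cite{GNR}. We add to the excess estimate proved there a linear height bound, of a type familiar for chord-arc surfaces \cite{Sem}. We also use the standard observation that compactness improves the vanishing of a Hausdorff measure to a dimension gap.

The main point in Theorem \ref{theo:sing} is the linear dependence on $\Lambda$, which a compactness argument does not give. We place a probability measure on $\Sigma(E)$ and follow its entropy along the heat flow. The entropy is controlled by conditional covariance matrices. Their small eigenvalues are in turn bounded through the monotonicity formula, by a version of the $L^2$ best approximation argument of \cite{NV}. The link between such covariances and dimension is known in information theory \cite{WV}, and entropy along the heat flow was recently applied to a different problem of geometric measure theory in \cite{DGPR}. For (iii) we bend the axis of a cylinder over the Simons cone into a von Koch curve, and we transport a subcalibration of the type used in \cite{DPP,DPM}.

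For Theorem \ref{theo:bilip} we repeatedly wrinkle a hyperplane with slope $\delta$. At each step we leave a periodic family of holes of relative size $s$, in which no further wrinkling takes place. The holes keep the excess of order $\delta^2/s^{n-1}$. Each wrinkling lengthens curves by a factor $1+c\delta^2$, whereas going around the holes only costs a factor $1+O(s^n)$. This gap between the volume of the holes and the cost of avoiding them is Bishop's idea \cite{Bis}. The iteration which forces ever larger stretching is in the spirit of Burago and Kleiner \cite{BK}.

\section{Definitions and notation}
Our reference for sets of finite perimeter is \cite{Maggi}. We identify $E$ with its set of points of density one. We write $\partial E$ for the support of $D\chi_E$, $\partial^*E$ for the reduced boundary and $\nu_E$ for the outer normal. Integrals over boundaries are taken with respect to $\HH^{n-1}$.

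\begin{definition}\label{def:anis}
A uniformly elliptic and regular anisotropy is a function $\Phi(x,\nu)$, convex and positively one-homogeneous in $\nu$, such that for some $\lambda\ge1$, $\ell\ge0$, all $x,y,e\in\R^n$ and all unit vectors $\nu\neq\nu'$,
\begin{gather*}
\lambda^{-1}\le\Phi(x,\nu)\le\lambda,\qquad \nabla^2\Phi(x,\nu)e\cdot e\ge\lambda^{-1}|e-(e\cdot\nu)\nu|^2,\\
|\Phi(x,\nu)-\Phi(y,\nu)|+|\nabla\Phi(x,\nu)-\nabla\Phi(y,\nu)|\le\ell|x-y|,\\
|\nabla\Phi(x,\nu)|+|\nabla^2\Phi(x,\nu)|+\frac{|\nabla^2\Phi(x,\nu)-\nabla^2\Phi(x,\nu')|}{|\nu-\nu'|}\le\lambda .
\end{gather*}
Derivatives are taken in $\nu$. We set $P_\Phi(E,U)=\int_{\partial^*E\cap U}\Phi(x,\nu_E)$.
\end{definition}

The notations $A\les B$ and $A=O(B)$ involve universal constants, and $A\ll1$ means that $A$ is below a small universal constant.

\begin{definition}
$E$ is $\delta$-Reifenberg flat in a ball $B$ if for all $y\in\partial E$ and $B_r(y)\subset B$ there is a hyperplane $H\ni y$ with two properties. First, the Hausdorff distance between $\partial E\cap B_r(y)$ and $H\cap B_r(y)$ is at most $\delta r$. Second, one component of $B_r(y)\cap\{\dist(\cdot,H)\ge2\delta r\}$ lies in $E$ and the other lies in $E^c$.
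\end{definition}

For $x\in\R^n$ and $r>0$, the excess is
\[
\Exc(E,x,r)=\min_{|e|=1}r^{1-n}\int_{\partial^*E\cap B_r(x)}(1-e\cdot\nu_E)
=\min_{|e|=1}r^{1-n}\int_{\partial^*E\cap B_r(x)}\frac{|e-\nu_E|^2}2 .
\]
If $E\Delta F\Subset B_r(x)$, then $\nu_E$ and $\nu_F$ have the same integral in $B_r(x)$. Therefore
\begin{equation}\label{eq:calib}
P(E,B_r(x))\le P(F,B_r(x))+\Exc(E,x,r)\,r^{n-1}.
\end{equation}

We use the following local results from \cite{GNR}: Propositions 3.1, 4.2 and 4.4, and Lemma 4.6 in the form given in the proof of Proposition 4.1 there.

\begin{proposition}[\cite{GNR}]\label{prop:GNR}
There are universal $\eps_1>0$ and $\theta\in(0,1/4]$ such that the following holds. Let $E$ be a $(\Lambda,r_0)$-minimizer with $\Lambda\le\eps_1$, let $x\in\partial E$ and $r\le r_0$. Then
\begin{equation}\label{eq:dens}
\min(|E\cap B_r(x)|,|B_r(x)\setminus E|)\ges r^n,\qquad r^{n-1}\les P(E,B_r(x))\les r^{n-1}.
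\end{equation}
If moreover $\Exc(E,x,r)+\ell r\le\eps_1$, then
\begin{equation}\label{eq:step}
\Exc(E,x,\theta r)\le\tfrac12\Exc(E,x,r)+C(\Lambda+\ell r).
\end{equation}
In this case, let $e$ realize $\Exc(E,x,r)$, and let $\mathcal C$ be the cylinder with centre $x$, axis $e$, and radius and half-height $r/3$. The part of $\mathcal C$ where $(y-x)\cdot e<-r/24$ lies in $E$, and the part where $(y-x)\cdot e>r/24$ lies in $E^c$. On the middle disk of $\mathcal C$ there is a $1$-Lipschitz function $u$ with $|u|\le r/24$ and
\begin{equation}\label{eq:lip}
\HH^{n-1}\big((\partial E\cap\mathcal C)\,\Delta\operatorname{graph}u\big)+\int|\nabla u|^2\les r^{n-1}\Exc(E,x,r).
\end{equation}
\end{proposition}

By \eqref{eq:dens}, $\HH^{n-1}(\partial E\setminus\partial^*E)=0$. We also use two classical facts about the case $\Lambda=\ell=0$. The singular set is then empty for $n\le3$ and $\HH^{n-3}$-null for $n\ge4$ \cite{SSA}. For the Euclidean perimeter, it is empty for $n\le7$ and has Hausdorff dimension at most $n-8$ for $n\ge8$ \cite[Theorem 28.1]{Maggi}.

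\section{Flatness and compactness}
In this section $E$ is a $(\Lambda,r_0)$-minimizer with $\Lambda\ll1$. Define $\alpha$ by $\theta^\alpha=1/2$. Iterating \eqref{eq:step}, we find a universal $\eps_2>0$ such that, if $y\in\partial E$, $r\le r_0$ and $\Exc(E,y,r)+\ell r\le\eps_2$, then
\begin{equation}\label{eq:decay}
\Exc(E,y,s)+\ell s\les(s/r)^\alpha+\Lambda\qquad\text{for }s\le r.
\end{equation}

\begin{definition}\label{def:sing}
A point $x\in\partial E$ is regular if $\Exc(E,x,r)+\ell r<2^{-n}\eps_2$ for some $r\le r_0$. The remaining points of $\partial E$ form the singular set $\Sigma(E)$.
\end{definition}

For such $x$ and $r$, estimate \eqref{eq:decay} applies with radius $r/2$ at every $y\in\partial E\cap B_{r/2}(x)$. Hence $\Sigma(E)$ is closed, and it does not change if $r_0$ is decreased. For $\Lambda=0$ it is the usual singular set.

\subsection{A linear height bound}
\begin{proposition}\label{prop:height}
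Let $x\in\partial E$, $6r\le r_0$ and $\delta\ll1$. Assume that $\Exc(E,y,s)+\ell s\le\delta^2$ for all $y\in\partial E\cap B_r(x)$ and $s\le6r$. Then the two conditions of $C\delta$-Reifenberg flatness hold for the ball $B_r(x)$.
\end{proposition}

\begin{proof}
For $y\in\partial E\cap B_r(x)$ and $s\le2r$, let $e_{y,s}$ and $u$ be given by Proposition \ref{prop:GNR} in $B_{3s}(y)$. Let $\bar u$ be the mean of $u$, and set
\[
a_{y,s}(z)=(z-y)\cdot e_{y,s}-\bar u,\qquad G_{y,s}=\partial E\cap B_s(y)\cap\operatorname{graph}u .
\]
Then $|a_{y,s}(y)|\le s$. By \eqref{eq:lip} and the Poincar\'e inequality,
\[
\HH^{n-1}(\partial E\cap B_s(y)\setminus G_{y,s})+\int_{G_{y,s}}\Big(\frac{a_{y,s}^2}{s^2}+|\nu_E-e_{y,s}|^2\Big)\les\delta^2s^{n-1}.
\]
Let $B_{s/2}(y')\subset B_s(y)$ be two such balls. By \eqref{eq:dens}, $G_{y,s}\cap G_{y',s/2}$ has measure $\ges s^{n-1}$. It thus contains a point where both affine functions are $O(\delta s)$ and both of their gradients are within $O(\delta)$ of $\nu_E$. It follows that $|a_{y,s}-a_{y',s/2}|\les\delta s$ on $B_s(y)$.

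Summing along $B_{2r}(x)\supset B_r(y)\supset B_{r/2}(y)\supset\cdots$ gives $|a_{x,2r}(y)|\les\delta r$. We subtract the same estimate for $y=x$ and get
\[
|(y-x)\cdot e_{x,2r}|\le C\delta r\qquad\text{for }y\in\partial E\cap B_r(x).
\]
The two caps of $B_r(x)$ outside this slab do not meet $\partial E$. By Proposition \ref{prop:GNR} in $B_{6r}(x)$, one lies in $E$ and the other in $E^c$. Every segment parallel to $e_{x,2r}$ which joins the caps therefore meets $\partial E$. This gives the remaining half of the Hausdorff distance estimate.
\end{proof}

\subsection{Compactness}
The next lemma is essentially contained in \cite[Section 5]{GNR}.

\begin{lemma}\label{lem:comp}
Let $E_j$ be $(\Lambda_j,r_0)$-minimizers for anisotropies $\Phi_j$ with the same $\lambda$, and let $\Lambda_j+\ell_j\to0$. Along a subsequence, $\Phi_j$ converges to an anisotropy $\Phi_\infty$ independent of $x$, and $E_j$ converges in $L^1_{\rm loc}$ to a $(0,r_0)$-minimizer $F$ of $P_{\Phi_\infty}$. Moreover, $P_{\Phi_j}(E_j,B)\to P_{\Phi_\infty}(F,B)$ for every ball with $P(F,\partial B)=0$. Every limit of points $x_j\in\Sigma(E_j)$ belongs to $\Sigma(F)$.
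\end{lemma}

\begin{proof}
The limits exist by the Arzel\`a--Ascoli theorem and \eqref{eq:dens}. Let $G\Delta F\Subset B$, where $B$ has radius less than $r_0$, $P(F,\partial B)=0$, and the traces of $E_j$ on $\partial B$ converge to that of $F$. Up to subsequences, almost every radius has these properties. Testing \eqref{eq:min} with $(G\cap B)\cup(E_j\setminus B)$ gives $\limsup P_{\Phi_j}(E_j,B)\le P_{\Phi_\infty}(G,B)$. Together with lower semicontinuity, this proves that $F$ is minimizing. The choice $G=F$ gives weak convergence of the energy measures.

By ellipticity, $\Phi_\infty(\nu)-\nabla\Phi_\infty(e)\cdot\nu$ is comparable to $1-e\cdot\nu$ for unit vectors $e,\nu$. The integral of the first quantity passes to the limit. So if $x_j\to x$, then for almost every $r$,
\[
\limsup_j\Exc(E_j,x_j,r/2)\les\Exc(F,x,r).
\]
If $x\notin\Sigma(F)$, the right-hand side tends to zero with $r$, and then $x_j\notin\Sigma(E_j)$ for large $j$.
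\end{proof}

\section{The singular set in the isotropic case}
Throughout this section $E$ is an $\omega$-minimizer with $\omega\le\Lambda\ll1$. We prove the following two statements.

\begin{proposition}\label{prop:packing}
If $n\ge8$, then \eqref{eq:packing} holds.
\end{proposition}

\begin{proposition}\label{prop:eight}
If $n=8$, then every point of $\Sigma(E)$ is isolated.
\end{proposition}

\subsection{Monotonicity and lack of symmetry}
Set $\Theta(x,r)=r^{1-n}P(E,B_r(x))$.

\begin{lemma}
For $0<r<R\le r_0$,
\begin{equation}\label{eq:mono}
\frac12\int_{\partial E\cap B_R(x)\setminus B_r(x)}\frac{((z-x)\cdot\nu_E)^2}{|z-x|^{n+1}}\le\Theta(x,R)-\Theta(x,r)+(n-1)\int_r^R\omega(s)\frac{ds}s .
\end{equation}
\end{lemma}

\begin{proof}
Let $x=0$. Comparison with the cone over $E\cap\partial B_s$ gives, for almost every $s$,
\[
P(E,B_s)\le\frac s{n-1}\HH^{n-2}(\partial^*E\cap\partial B_s)+\omega(s)s^{n-1}.
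\]
Multiply by $(n-1)s^{-n}$ and integrate over $(r,R)$, using Fubini's theorem on the left and the coarea formula on the right. With $M=\partial E\cap B_R\setminus B_r$ and $q=z\cdot\nu_E/|z|$, we obtain
\[
\Theta(0,r)-\Theta(0,R)+\int_M|z|^{1-n}\le\int_M|z|^{1-n}\sqrt{1-q^2}+(n-1)\int_r^R\omega(s)\frac{ds}s .
\]
It remains to use $\sqrt{1-q^2}\le1-q^2/2$.
\end{proof}

\begin{lemma}\label{lem:nosym}
Let $n\ge8$, $x\in\Sigma(E)$ and $r\le r_0$. If $\Pi$ is the orthogonal projection onto a subspace of dimension $n-7$, then
\[
\int_{\partial E\cap B_r(x)}|\Pi\nu_E|^2\ges r^{n-1}.
\]
\end{lemma}

\begin{proof}
Otherwise, after rescaling, there are counterexamples with $x=0$, $r=1$, $\Lambda_j\to0$ and integrals tending to zero. Lemma \ref{lem:comp} yields a local perimeter minimizer $F$ with $0\in\Sigma(F)$, and a subspace $V$ of dimension $n-7$ such that $\partial_v\chi_F=0$ in $B_1$ for all $v\in V$. Then $V\cap B_1\subset\Sigma(F)$, which contradicts $\dim_{\HH}\Sigma(F)\le n-8$.
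\end{proof}

\subsection{An entropy estimate}
The following lemma concerns arbitrary finite sets. It plays the role of a discrete Reifenberg theorem.

\begin{lemma}\label{lem:entropy}
Let $0<r\le1$ and let $S\subset B_1$ be nonempty and $r$-separated. Let $X$ be uniformly distributed on $S$, and let $Z$ be an independent standard Gaussian vector in $\R^n$. Denote by $\beta_1(s)\ge\dots\ge\beta_n(s)\ge0$ the eigenvalues of the random matrix
\[
K_s=s^{-2}\Cov(X\mid X+sZ).
\]
Then, for every integer $0\le k<n$,
\[
\log\#S\le k\log\frac1r+C+2n\int_r^1\EE\beta_{k+1}(s)\,\frac{ds}s .
\]
\end{lemma}

\begin{proof}
Let $p_t$ be the density of $X+\sqrt tZ$. It is a finite sum of Gaussians and solves $\partial_tp_t=\frac12\Delta p_t$. Set
\[
h(t)=-\int p_t\log p_t,\qquad J(t)=\int p_t|\nabla\log p_t|^2=-\int p_t\,\Delta\log p_t .
\]
Integration by parts gives the classical identities (see \cite{Vil})
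\[
h'=\tfrac12J,\qquad J'=-\int p_t\,|D^2\log p_t|^2,
\]
with the Hilbert--Schmidt norm. Differentiating the explicit formula for $p_t$ twice, we find
\[
t\,D^2\log p_t(y)=t^{-1}\Cov(X\mid X+\sqrt tZ=y)-\mathrm{Id}.
\]
Hence $0\le tJ(t)\le n$. Discarding the first $k$ eigenvalues, we also get
\[
-t^2J'(t)=\EE\sum_{i=1}^n\big(1-\beta_i(\sqrt t)\big)^2\ge n-k-2n\,\EE\beta_{k+1}(\sqrt t).
\]
Therefore
\begin{align*}
h(1)-h(r^2)&=\frac12\big[tJ\big]_{r^2}^1-\frac12\int_{r^2}^1tJ'\,dt\\
&\ge-\frac n2+(n-k)\log\frac1r-2n\int_r^1\EE\beta_{k+1}(s)\frac{ds}s .
\end{align*}
We have $h(1)\le C$, since $\EE|X+Z|^2\le n+1$. Since $S$ is $r$-separated, $p_{r^2}\les(r^n\#S)^{-1}$, so that $h(r^2)\ge\log\#S-n\log\frac1r-C$. These three inequalities prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:packing}]
We may assume that $B_R(x)=B_1$, so that $r_0\ge1$. Set $k=n-8$ and $I=1+\int_r^1\omega(s)\,ds/s$. For $x\in\partial E$ define
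\[
W(x,s)=s^{-n-1}\int_{\partial E\cap B_s(x)}((z-x)\cdot\nu_E)^2 .
\]
Fubini's theorem, \eqref{eq:mono} and \eqref{eq:dens} give
\[
\int_r^1W(x,s)\frac{ds}s\le\int_{\partial E\cap B_1(x)}\frac{((z-x)\cdot\nu_E)^2}{\max(r,|z-x|)^{n+1}}\les I .
\]
For $s\ge1$, a covering by unit balls gives $W(x,s)\le s^{1-n}P(E,B_s(x))\les s$. Hence
\begin{equation}\label{eq:W}
\int_r^1W(x,As)\frac{ds}s\les I+A\qquad\text{for every }A\ge1 .
\end{equation}

Let $S\subset\Sigma(E)\cap B_1$ be nonempty and $r$-separated. We use the notation of Lemma \ref{lem:entropy}. Fix $s\le1$ and put $Y=X+sZ$. Let $x_Y$ be a point of $S$ closest to $Y$, and let $\Pi_Y$ be the projection onto the span of the first $k+1$ eigenvectors of $K_s$. Both are chosen as functions of $Y$. A variance is at most the mean square deviation from any constant, so for all $z,\nu\in\R^n$,
\[
s^2\beta_{k+1}(s)\,|\Pi_Y\nu|^2\le\operatorname{Var}(X\cdot\nu\mid Y)\le\EE\big[((z-X)\cdot\nu)^2\mid Y\big].
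\]
Take $\nu=\nu_E(z)$ and integrate over $z\in\partial E\cap B_s(x_Y)$. Since $k+1=n-7$, Lemma \ref{lem:nosym} gives
\[
\beta_{k+1}(s)\les\EE\Big[s^{-n-1}\int_{\partial E\cap B_s(x_Y)}((z-X)\cdot\nu_E)^2\ \Big|\ Y\Big].
\]
Now $|x_Y-X|\le2|Y-X|=2s|Z|$. Thus $B_s(x_Y)\subset B_{As}(X)$ with $A=1+2|Z|$, and
\[
\EE\beta_{k+1}(s)\les\EE\big[A^{n+1}W(X,As)\big].
\]
The variable $A$ does not depend on $s$ and has finite moments. By \eqref{eq:W}, $\int_r^1\EE\beta_{k+1}(s)\,ds/s\les I$. Lemma \ref{lem:entropy} now gives $\log\#S\le(n-8)\log\frac1r+CI$, which is \eqref{eq:packing}.
\end{proof}

\subsection{Dimension eight}
Let $\mathcal D$ be the set of values $P(K,B_1)$, where $K$ ranges over the nontrivial perimeter minimizing cones in $\R^8$. It is well known that $\mathcal D$ is finite. Indeed, by the regularity theory, the links of these cones form a smoothly compact family of minimal hypersurfaces of $\mathbb S^7$. By the \L ojasiewicz--Simon inequality \cite[Theorem 3]{Sim}, area is locally constant on this family.

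\begin{proof}[Proof of Proposition \ref{prop:eight}]
Let $0\in\Sigma(E)$ and write $\Theta(r)=\Theta(0,r)$. We first make two claims for $r\le r_0/4$. Both are proved by contradiction, rescaling to $r=1$ and applying Lemma \ref{lem:comp}. The limit $F$ gives no perimeter to spheres, because its regular part is a minimal hypersurface. So the ratios $\Theta$ converge at every radius.

\emph{(a) There is a universal $c_0>0$ such that, if $\Lambda\le c_0$ and $\Sigma(E)\cap\partial B_r\ne\emptyset$, then $\Theta(2r)-\Theta(r/2)\ge c_0$.} Otherwise the limit satisfies $\Theta_F(2)\le\Theta_F(1/2)$ and has a singular point on $\partial B_1$. By \eqref{eq:mono}, $F$ is conical in $B_2\setminus B_{1/2}$. Then $\Sigma(F)$ contains a segment, which is impossible.

\emph{(b) For every $\tau>0$ there is $c=c(\tau)\in(0,1)$ such that, if $\Lambda\le c$ and $\dist(\Theta(r),\mathcal D)\ge\tau$, then $\Theta(cr)\le\Theta(r)$.} Otherwise take counterexamples with $c_j\to0$. Since $\Lambda_j\log(1/c_j)\to0$, \eqref{eq:mono} gives $\Theta_j(s)\ge\Theta_j(c_j)-o(1)\ge\Theta_j(1)-o(1)$ for each $s\in(0,1)$. The limit is then a minimizing cone in $B_1$, so $\Theta_j(1)$ converges to a point of $\mathcal D$. This is a contradiction.

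Fix $\tau=c_0/(20(\#\mathcal D+1))$ and $c=c(\tau)$. Take $\Lambda\le\min(c_0,c)$ so small that $7\Lambda\log(1/c)\le\tau/2$. By \eqref{eq:mono},
\begin{equation}\label{eq:slow}
\Theta(s)\le\Theta(r)+\tau/2\qquad\text{for }cr\le s\le r .
\end{equation}
Let $\Theta_-$ and $\Theta_+$ be the lower and upper limits of $\Theta$ at $0$, and suppose that $\Theta_+-\Theta_->c_0/2$. Then $(\Theta_-,\Theta_+)$ contains an interval $[b,b+\tau]$ at distance at least $\tau$ from $\mathcal D$. The inequality $\Theta(r)\le b+\tau/2$ passes from $r$ to $cr$: use \eqref{eq:slow} if $\Theta(r)\le b$, and (b) otherwise. It holds for some $r\le r_0/4$, hence for all the radii $c^ir$. By \eqref{eq:slow} we get $\Theta_+\le b+\tau$, a contradiction.

Thus $\Theta_+-\Theta_-\le c_0/2$. By (a), $\Sigma(E)\cap\partial B_r=\emptyset$ for all small $r>0$.
\end{proof}

\section{A Simons cone along a von Koch curve}
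This section provides the example for Theorem \ref{theo:sing} (iii).

\begin{proposition}\label{prop:koch}
For $n\ge9$ and $0<\delta\ll1$, there is a $(C\delta^2,\infty)$-minimizer $E$ of $P$ with $\dim_{\HH}\Sigma(E)\ge n-8+c\delta^2$.
\end{proposition}

\begin{proof}
We work in $\R^9$ until the last step. Write $x=(t,y)\in\R\times\R^8$ and $\rho=\rho(x)=|y|$.

\emph{Step 1: the curve.} Let $\kappa=2/(1+\cos\delta)$ and $f_0(t)=t\in\mathbb C$. Suppose that $f_k$ is affine on each interval $4^{-k}[m,m+1]$, $m\in\Z$. To define $f_{k+1}$, keep the values at the endpoints and multiply the derivative on the four quarters by $\kappa$, $\kappa e^{i\delta}$, $\kappa e^{-i\delta}$, $\kappa$. Then $|f_k'|=\kappa^k$, the argument of $f_k'$ jumps by at most $2\delta$, and $|f_{k+1}-f_k|\les\delta(\kappa/4)^k$. Let $f=\lim f_k$.

For every interval $I$ there is a map $A(t)=at+b$, with $a\in\mathbb C\setminus\{0\}$, such that
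\begin{equation}\label{eq:koch}
|f-A|\les\delta|a||I|\quad\text{on }I .
\end{equation}
Indeed, take an affine piece of $f_k$ if $4^{-k-1}<|I|\le4^{-k}$, and take $f_0$ if $|I|>1$. In particular, $|f(t)-f(s)|$ is comparable to $|t-s|^{1/D}$ for $|t-s|\le1$, where
\[
D=\frac{\log4}{\log(4/\kappa)}\in[1+c\delta^2,2).
\]
So $\Gamma=f(\R)\times\{0\}\subset\mathbb C\times\R^7=\R^9$ has, locally, Hausdorff and Minkowski dimension $D$.

\emph{Step 2: an extension of Beurling--Ahlfors type.} Let $\eta$ be a smooth even probability density supported in $[-1,1]$, and let $\eta_\rho=\rho^{-1}\eta(\cdot/\rho)$. Set $p(t,\rho)=f*\eta_\rho(t)$, $q=\partial_tp$ and
\[
\Psi(t,y)=\big(p+iy_1q,\ |q|y_2,\dots,|q|y_8\big),\qquad\Psi(t,0)=(f(t),0).
\]
With $A$ in place of $f$, this formula gives a similarity $S_A$ of ratio $|a|$.

Let $x=(t,y)$ and $r\ge\rho(x)$, and let $A$ be given by \eqref{eq:koch} for $I=[t-3r,t+3r]$. On $B_r(x)$, the derivatives of $p-A$ of order $m\le3$ in $(t,\rho)$ are $O(\delta|a|r\rho^{-m})$. Thus $|\Psi-S_A|\les\delta|a|r$ on $B_r(x)$. Taking $r=\rho(x)>0$ and writing $a(x)=|a|$ for this choice, we also get
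\begin{equation}\label{eq:DPsi}
|D\Psi-DS_A|+\rho|D^2\Psi|\les\delta a(x)\qquad\text{on }B_{\rho(x)/2}(x).
\end{equation}
Hence for \emph{every} ball there is a similarity $S$, of ratio $a(x,r)$, such that
\begin{equation}\label{eq:sim}
|\Psi-S|\les\delta\,a(x,r)\,r\qquad\text{on }B_r(x).
\end{equation}
Here we take $a(x,r)=a(x)$ if $r\le\rho(x)$.

By \eqref{eq:sim}, the ratios attached to nested balls of comparable radii differ by a factor $1+O(\delta)$. Consequently $a(x,r)r$ tends to $0$ as $r\to0$ and to $\infty$ as $r\to\infty$, and
\begin{equation}\label{eq:ratio}
a(x')\les(r/\rho(x'))^{C\delta}a(x,r)\qquad\text{if }x'\in B_r(x),\ r\ge\rho(x)/2 .
\end{equation}
It also follows from \eqref{eq:sim} that $\Psi$ is continuous, injective and proper. By invariance of domain it is a homeomorphism of $\R^9$, and by \eqref{eq:DPsi} it is a diffeomorphism off the axis $\{\rho=0\}$. Finally, $\Psi(B_r(x))$ contains the ball of radius $a(x,r)r/2$ about $\Psi(x)$. So for every $x$ and $R$ there is $r$ with
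\begin{equation}\label{eq:balls}
B_R(\Psi(x))\subset\Psi(B_r(x)),\qquad a(x,r)r\les R .
\end{equation}

\emph{Step 3: the vector field.} Write $y=(y',y'')\in\R^4\times\R^4$, $u=|y'|$ and $v=|y''|$. Let $K=\{u<v\}\subset\R^9$ and $E=\Psi(K)$. Off the axis, the unit field
\[
X=\frac{(0,\ u^{3/2}y',\ -v^{3/2}y'')}{(u^5+v^5)^{1/2}}
\]
is $C^1$, satisfies $|DX|\les1/\rho$, and equals $\nu_K$ on $\partial K$. A computation gives
\[
(u^5+v^5)^{3/2}\Div X=3(u^{13/2}-v^{13/2})-\tfrac{11}2(uv)^{3/2}(u^{7/2}-v^{7/2}).
\]
Since $\sinh(7\tau)\le\frac7{13}\sinh(13\tau)$ for $\tau\ge0$, the right-hand side is at least $\frac1{26}(u^{13/2}-v^{13/2})$ when $u\ge v$. By antisymmetry,
\begin{equation}\label{eq:divX}
\operatorname{sign}(u-v)\Div X\ges|u-v|/\rho^2 .
\end{equation}

Define a unit field $Y$ on $\R^9\setminus\Gamma$ by $Y\circ\Psi=D\Psi^{-T}X/|D\Psi^{-T}X|$. It equals $\nu_E$ on $\partial E\setminus\Gamma$. By \eqref{eq:DPsi},
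\[
(\Div Y)(\Psi(x))=a(x)^{-1}\big(\Div X(x)+O(\delta/\rho)\big).
\]
Let $g=(\Div Y)^+\chi_E+(\Div Y)^-\chi_{E^c}$. By \eqref{eq:divX}, $g\circ\Psi$ vanishes outside $G=\{|u-v|\le C\delta\rho\}$, and $g\circ\Psi\les\delta/(a\rho)$ on $G$. The Jacobian of $\Psi$ is $O(a^9)$. We claim that
\[
\int_{\Psi(B_r(x))}g\les\delta\int_{G\cap B_r(x)}\frac{a^8}\rho\les\delta^2\big(a(x,r)r\big)^8 .
\]
Only the second inequality needs proof. If $r\le\rho(x)/2$, it follows from $|G\cap B_r(x)|\les\delta\rho(x)r^8$. Otherwise $\rho\le3r$ on $B_r(x)$. As $G$ occupies a fraction $O(\delta)$ of each sphere $\{t\}\times\{|y|=\rho\}$, \eqref{eq:ratio} gives
\[
\int_{G\cap B_r(x)}\frac{a^8}\rho\les a(x,r)^8\,\delta r\int_0^{3r}(r/\rho)^{C\delta}\rho^6\,d\rho\les\delta\,a(x,r)^8r^8 .
\]
This proves the claim. By \eqref{eq:balls}, $\int_Bg\les\delta^2R^8$ for every ball $B$ of radius $R$.

\emph{Step 4: conclusion.} By \eqref{eq:ratio} and $\HH^8(\Gamma)=0$, the boundary of $E$ has locally finite $\HH^8$ measure. Let $E\Delta F\Subset B$, with $B$ of radius $R$. Since $D<2$, there are smooth functions $0\le\zeta_j\le1$, vanishing near $\Gamma$, with $\zeta_j\to1$ off $\Gamma$ and $\int_B|\nabla\zeta_j|\to0$. The divergence theorem for $\zeta_jY$ gives in the limit
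\[
P(E,B)-P(F,B)\le\limsup_j\int(\chi_E-\chi_F)\,\zeta_j\Div Y\le\int_Bg\les\delta^2R^8 .
\]
For $n>9$ we take $E\times\R^{n-9}$ and the field $(Y,0)$. The same argument then gives the error $C\delta^2R^{n-1}$.

The boundary is smooth outside $\Gamma\times\R^{n-9}$. At each point of this set and at every scale, \eqref{eq:sim} shows that the boundary is within relative Hausdorff distance $O(\delta)$ of a rotated copy of $\partial K\times\R^{n-9}$. By \eqref{eq:decay} and Proposition \ref{prop:height}, such a point is not regular. So the singular set is $\Gamma\times\R^{n-9}$, which has dimension $n-9+D$.
\end{proof}

\section{Wrinkled hyperplanes}
Let $d=n-1\ge2$, and denote balls of $\R^d$ by $B'_r$. For $L\ge1$, a map $g$ from a subset of $\R^d$ to $\R^n$ is called \emph{$L$-admissible} if
\[
L^{-1}|x-y|\le|g(x)-g(y)|\le|x-y|\qquad\text{for all }x,y.
\]
Here we construct the building block for Theorem \ref{theo:bilip}.

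\begin{proposition}\label{prop:patch}
Let $L\ge1$ and $\mu>0$. There are a smooth open set $G\subset\R^n$ with $G\Delta\{x_n<0\}\Subset B_1$, a point $p\in\partial G\cap B_1$ and $\eta\in(0,1)$ such that:
\begin{itemize}
\item[(i)] $\Exc(G,x,r)\le\mu$ for all $x\in\R^n$ and $r>0$;
\item[(ii)] no $L$-admissible map $g:\overline{B'_1}\to\R^n$ satisfies both $|g(0)-p|\le\eta$ and $\sup\dist(g,\partial G)\le\eta$.
\end{itemize}
\end{proposition}

\subsection{Wrinkles and holes}
Let
\[
w(x)=\sum_{m=1}^d2^{-m}\dist(x_m,\Z).
\]
This function is $\Z^d$-periodic and $1$-Lipschitz, takes values in $[0,\frac12]$, and is affine on each cube of the grid $\frac12\Z^d$. For $0<\delta\le1$, let $T$ be the graph of $\delta w$.

\begin{lemma}\label{lem:wrinkle}
There is $c_1=c_1(d)\in(0,1)$ such that every curve in $T$ with endpoints $p,q$ has length at least $(1+c_1\delta^2)|p-q|-C$.
\end{lemma}

\begin{proof}
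The function $w$ is not constant on any line $x+\R v$. Indeed, let $\xi$ be the least nonzero $|v_m|$. In the Fourier expansion of $t\mapsto w(x+tv)$, the coefficient of $e^{2\pi i\xi t}$ is $-\pi^{-2}\sum_{|v_m|=\xi}2^{-m}e^{\pm2\pi ix_m}$. It is nonzero, because the first term of the sum outweighs all the others together.

Being bounded, $w$ is therefore not affine on any line. By periodicity and compactness, there are $l\ge1$ and $c>0$ such that on each segment of length $l$, the function $w$ differs somewhere by at least $c$ from its affine interpolation between the endpoints.

Suppose first that the projections of $p$ and $q$ to $\R^d$ are at distance $l$. The chord $[p,q]$ then contains a point at distance at least $c\delta/2$ from $T$. The curve crosses the hyperplane through this point orthogonal to the chord. So its length is at least $(|p-q|^2+c^2\delta^2)^{1/2}\ge(1+c_1\delta^2)|p-q|$. A general curve splits into arcs of this kind and a last arc whose endpoints are at distance at most $2l$.
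\end{proof}

For $0<s<1/4$, set $D_s=\Z^d+\overline{B'_s}$, and let $H$ be the part of $T$ above $D_s$. We call the components of $H$ holes.

\begin{lemma}\label{lem:holes}
Let $L\ge1$ and $0<\mu\le1$. There are $s\in(0,1/4)$, $\kappa\in(0,1)$ and $R\ge1$ such that the following holds with $\delta^2=\mu s^d$. Let $g:\R^d\to T$ be $L$-admissible, and suppose that the operator norm of $Dg$ is at most $\sigma$ almost everywhere outside $g^{-1}(H)$. Then $\sigma\ge1/L$ and
\[
|g(x)-g(y)|\le(1-2\kappa)\sigma R\qquad\text{whenever }|x-y|=R .
\]
\end{lemma}

\begin{proof}
Take $s$ so small that $\rho=5Ls<1/100$. For each hole met by $g$, choose a point $z$ in its preimage. These points are $\frac12$-separated, and the balls $B'_\rho(z)$ cover $g^{-1}(H)$. The complement of $g^{-1}(H)$ is thus a nonempty open set, on which $g$ is locally $\sigma$-Lipschitz. In particular $\sigma\ge1/L$.

There are $O(R)$ points $z$ within distance $2$ of $[x,y]$. Each of them is within distance $\rho$ of $[x+v,y+v]$ only for a set of $v\in B_1'$ of measure $O(\rho^{d-1})$. Hence for some $v\in B'_1$ this translated segment meets $O(R\rho^{d-1})$ of the balls.

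We go around each of these balls as follows. Let $e=(y-x)/R$, and let $m$ be the projection of $z$ onto the line containing the segment. Since $d\ge2$, there is a unit vector $e'\perp e$ with $e'\cdot(z-m)\le0$. Replace $[m-e/10,m+e/10]$ by the broken line through $m+4\rho e'$, first prolonging the segment if necessary. This broken line avoids $B'_\rho(z)$ and stays in $B'_{1/5}(z)$, so it meets no other ball and no other detour. It adds $O(\rho^2)$ to the length.

We obtain a curve outside $g^{-1}(H)$, of length at most $(1+C\rho^{d+1})R+C$, whose endpoints are within distance $2$ of $x$ and $y$. Apply Lemma \ref{lem:wrinkle} to its image. Using $1\le L\sigma$, we get
\[
(1+c_1\mu s^d)\,|g(x)-g(y)|\le\sigma R\Big(1+C(Ls)^{d+1}+\frac{CL}R\Big).
\]
Choose first $s$ small and then $R$ large, so that $C(Ls)^{d+1}+CL/R\le\frac12c_1\mu s^d$. The lemma follows.
\end{proof}

\subsection{The iteration}
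Fix $L$ and $\mu\ll1$, and take $s,\delta,\kappa,R$ from Lemma \ref{lem:holes}. For a large integer $j>R$, set
\[
Q^j=(-j^2,j^2)^n,\qquad\widehat Q^j=[-j^2+2j,\,j^2-2j]^n,\qquad\Omega^j=[-j^2+2,\,j^2-2]^d .
\]
Mollify $w$ with an even kernel supported in $B'_{1/j}$. Multiply the result by a cutoff which equals $1$ on $\Omega^j$ and has compact support in $(-j^2,j^2)^d$. This gives a smooth function $w_j$ with $0\le w_j\le1$ and $|\nabla w_j|\le2$. Let
\[
G_0^j=\{x_n<0\},\qquad G_1^j=\{x_n<\delta w_j(x')\}.
\]

We choose finitely many disjoint open $n$-dimensional cubes $Q_i$, called children, of a common side $h_j\le1/j$, with the following properties.
\begin{itemize}
\item[(C1)] The ball of radius $3nh_j$ concentric with $Q_i$ lies in $Q^j$. In this ball $G_1^j$ is a half-space whose boundary bisects $Q_i$ parallel to two faces. We call $Q_i\cap\partial G^j_1$ the section of $Q_i$.
\item[(C2)] The projections of the sections to $\R^d$ avoid $D_s$. In each unit lattice cell of $\Omega^j$, they cover the complement of $D_s$ up to measure $O(1/j)$.
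\end{itemize}
To find them, remove from $\Omega^j$ the set $D_s$ and the closed $1/j$-neighbourhood of the hyperplanes of the grid $\frac12\Z^d$. Above the rest, $\partial G_1^j$ consists of finitely many flat pieces. On each piece take a sufficiently fine grid of mesh $h_j$, and use as sections its cells at distance at least $10nh_j$ from the boundary of the piece.

Let $\phi_i$ be a similarity, of ratio $t_j=h_j/(2j^2)$, which maps $Q^j$ onto $Q_i$ and $G_0^j\cap Q^j$ onto $G_1^j\cap Q_i$. Define inductively
\[
G_{k+1}^j=\Big(G_1^j\setminus\bigcup_iQ_i\Big)\cup\bigcup_i\phi_i(G_k^j\cap Q^j).
\]
Each $G_k^j$ is smooth and equals $G_0^j$ outside a compact subset of $Q^j$. For $k\ge1$, its boundary is within distance $\sqrt nh_j$ of $\partial G_1^j$. In particular $\partial G_k^j\subset\{|x_n|\le2\}$ for all $k$. The cube $Q^j$ has generation $0$, and its images under compositions of $m$ of the maps $\phi_i$ have generation $m$.

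\begin{lemma}\label{lem:excess}
We have $\Exc(G_k^j,x,r)\les\mu$ for all $k$, $x$ and $r$. The constant depends only on $n$.
\end{lemma}

\begin{proof}
We drop the index $j$, take $k\ge1$, and rescale $Q$ to have side $1$. Let $a_k=P(G_k,Q)-1$, and let $q$ be the total area of the sections. Then
\[
a_1\les\delta^2,\qquad a_{k+1}=a_1+qa_k .
\]
By (C2), $q\le(1+C\delta^2)(1-|B_1'|s^d)\le1-cs^d$, because $\delta^2=\mu s^d$ and $\mu\ll1$. Hence $a_k\les\delta^2/s^d=\mu$.

Let $Q'$ be a cube of generation $m\le k$ and side $h$, whose section has outer normal $\nu'$. In $Q'$ the set $G_k$ is a copy of $G_{k-m}$, and the integral of its normal is $h^d\nu'$. So for every unit vector $e$,
\begin{equation}\label{eq:cube}
\int_{\partial G_k\cap Q'}(1-e\cdot\nu_{G_k})=h^d(a_{k-m}+1-e\cdot\nu').
\end{equation}
If $B=B_r(x)$ misses $Q$, or if $r>1$, the lemma follows by taking $Q'=Q$ and $e=e_n$.

Otherwise, let $m\le k-1$ be the largest integer such that $B$ meets a cube of generation $m$ and side at least $r$. By (C1), $G_m$ coincides with one half-space, of normal $e$, on $B$ and on all cubes of generation $m$ which meet $B$. In these sets $\partial G_{m+1}$ is part of a $2\delta$-Lipschitz graph over $e^\perp$, on which $1-e\cdot\nu\les\delta^2$. If $m=k-1$ we are done.

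If $m<k-1$, then $G_k$ differs from $G_{m+1}$ only inside cubes of generation $m+1$. Those which meet $B$ have side less than $r$. Their sections are disjoint subsets of the graph, contained in $B_{Cr}(x)$, so their total area is $O(r^d)$. Summing \eqref{eq:cube} over these cubes, and adding the part of the graph in $B$, gives
\[
\int_{\partial G_k\cap B}(1-e\cdot\nu_{G_k})\les(\mu+\delta^2)r^d\les\mu r^d.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:nomap}
For some $j$ and $k$, there is no $L$-admissible map $g:\overline{B'_j}\to\partial G_k^j$ with $g(0)\in\widehat Q^j$.
\end{lemma}

\begin{proof}
Let $\sigma_k^j$ be the supremum of $|g(y)-g(0)|/R$ over all such maps and all $|y|=R$. Set $\sigma^j_k=0$ if there is no such map. Then $\sigma_k^j\in\{0\}\cup[1/L,1]$. It is therefore enough to find $j$ such that
\[
\sigma_{k+1}^j\le(1-\kappa)\sigma_k^j\qquad\text{for all }k .
\]
Suppose that there is none. For each large $j$ we then have an index $k_j$, an $L$-admissible map $g_j:\overline{B'_j}\to\partial G^j_{k_j+1}$ with $g_j(0)\in\widehat Q^j$, and a point $y_j$ with $|y_j|=R$, such that
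\begin{equation}\label{eq:stretch}
|g_j(y_j)-g_j(0)|>(1-\kappa)\sigma_jR,\qquad\text{where }\sigma_j=\sigma^j_{k_j}.
\end{equation}
The image of $g_j$ lies above $\Omega^j$, and within distance $O(1/j)$ of $T$. Choose $z_j\in\Z^d\times\{0\}$ with $g_j(0)-z_j$ bounded. Along a subsequence, $\sigma_j\to\sigma$, $y_j\to y$, and $g_j-z_j$ converges locally uniformly to an $L$-admissible map $g:\R^d\to T$.

Fix a compact set $K\subset\R^d\setminus g^{-1}(H)$. Call $x\in K$ good (for the index $j$) if $g_j(x)\in\phi_i(\widehat Q^j)$ for some $i$. For a good $x$ and large $j$, the map $\xi\mapsto\phi_i^{-1}(g_j(x+t_j\xi))$ is $L$-admissible on $\overline{B'_j}$ and sends $0$ into $\widehat Q^j$. Its image lies in $Q^j$, hence in $\partial G^j_{k_j}$. By the definition of $\sigma_j$,
\begin{equation}\label{eq:quot}
\frac{|g_j(x+t_jRe)-g_j(x)|}{t_jR}\le\sigma_j\qquad\text{for every unit vector }e .
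\end{equation}

We claim that the points of $K$ which are not good have measure at most $C_{K,L}/j$. For large $j$, the projection of $g_j(K)$ avoids $D_s$ and meets at most $C_K$ lattice cells. By (C2), the part of $g_j(K)$ outside the children has $\HH^d$ measure at most $C_K/j$. As $g_j^{-1}$ is $L$-Lipschitz, its preimage satisfies the claimed bound. Next, $\partial G^j_{k_j}\cap Q^j\setminus\widehat Q^j$ lies in $\{|x_n|\le2\}$, so it is covered by $O(j^{d-1})$ balls of radius $j$. Thus $g_j^{-1}(Q_i\setminus\phi_i(\widehat Q^j))$ has measure
\[
\les j^{d-1}(Lt_jj)^d\les L^dh_j^d/j .
\]
At most $C_Kh_j^{-d}$ children meet $g_j(K)$, and the claim follows.

The difference quotients in \eqref{eq:quot} are bounded and converge to $\partial_eg$ in the sense of distributions, hence weakly-$*$ in $L^\infty(K)$. So $|\partial_eg|\le\sigma$ almost everywhere in $K$. Since $K$ and $e$ are arbitrary, Lemma \ref{lem:holes} applies. It gives $\sigma>0$ and $|g(y)-g(0)|\le(1-2\kappa)\sigma R$, which contradicts \eqref{eq:stretch}.
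\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:patch}]
We may assume $\mu\le1$. Run the construction with $\mu/C$ in place of $\mu$, for a large $C=C(n)$, and take $j,k$ from Lemma \ref{lem:nomap}. Choose $p\in\partial G_k^j\cap\widehat Q^j$, for instance on the $x_n$-axis. Shrink the whole picture so that $Q^j\Subset B_1$, and call the resulting set $G$. Property (i) is Lemma \ref{lem:excess}. If (ii) failed for every $\eta$, the Arzel\`a--Ascoli theorem would give an $L$-admissible map $g:\overline{B_1'}\to\partial G$ with $g(0)=p$. Scaling back and restricting to $\overline{B'_j}$ would contradict Lemma \ref{lem:nomap}.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We have already seen that $\Sigma(E)$ is closed. Near a regular point, \eqref{eq:decay} gives $\Exc(E,y,s)+\ell s\les\Lambda$ for all boundary points $y$ and all small $s$, uniformly in $y$. Proposition \ref{prop:height} with $\delta=C\sqrt\Lambda$ then proves (i).

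For $n\le3$, suppose that there are singular points for a sequence $\Lambda_j\to0$. Blow up around them so that $\ell_j\to0$ and $r_0\ge1$. Lemma \ref{lem:comp} produces a singular minimizer, which is impossible.

Let $n\ge4$. We claim that there is a universal $\eps>0$ with the following property. If $\Lambda\le\eps$ and $R\le\min(r_0,\eps/\ell)$, then $\Sigma(E)\cap\overline{B_R(x)}$ is covered by finitely many balls with radii $R_i\in[\eps R,R/2]$ such that $\sum_i(R_i/R)^{n-3}\le1/2$. If not, take counterexamples with $\eps_j\to0$, rescaled to the unit ball, and let $F$ be their limit. The set $\Sigma(F)\cap\overline{B_1}$ is compact and $\HH^{n-3}$-null. It is therefore covered by finitely many open balls with $R_i\le1/2$ and $\sum_iR_i^{n-3}\le1/2$. By Lemma \ref{lem:comp}, these balls also cover $\Sigma(E_j)\cap\overline{B_1}$ for large $j$. This is a contradiction.

Choose $\gamma\in(0,1)$ with $\eps^{-\gamma}\le2$. Then $\sum_iR_i^{n-3-\gamma}\le R^{n-3-\gamma}$. Apply the claim repeatedly to every ball of radius at least $r/2$. We end with a covering by balls with radii in $[\eps r/2,r/2)$, for which the same inequality holds. There are thus at most $C(R/r)^{n-3-\gamma}$ of them. Each contains at most one point of an $r$-separated set, which proves (ii).
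\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:sing}]
For $n\le7$, perimeter minimizers have no singular points. Lemma \ref{lem:comp} then gives $\Sigma(E)=\emptyset$ as above. For $n=8$, the set $\Sigma(E)$ is closed, and it is discrete by Proposition \ref{prop:eight}. Part (ii) is Proposition \ref{prop:packing}. Part (iii) is Proposition \ref{prop:koch} with $\delta^2=\Lambda/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:bilip}]
We may assume $\Lambda\ll1$. Let $G_i,p_i,\eta_i$ be given by Proposition \ref{prop:patch} with $L=i$ and $\mu=2^{-i}\Lambda$. Starting from $E_0=\{x_n<0\}$, we construct smooth sets $E_i$, each equal to $E_0$ outside a compact set. Write $e_i(r)=\sup_x\Exc(E_i,x,r)$.

Given $E_{i-1}$, choose a finite set $S_i\subset\partial E_{i-1}$ which is $1/i$-dense in $\partial E_{i-1}\cap B_i$. Let $\rho=\rho_i$ be small. In this paragraph and the next, constants may depend on $E_{i-1}$, $S_i$ and $G_i$, but not on $\rho$. Near each $z\in S_i$, write $\partial E_{i-1}$ as a graph over its tangent plane. Multiply the graph function by a cutoff, so that the set becomes a half-space in $B_\rho(z)$ and is unchanged outside $B_{3\rho}(z)$. The slope in $B_{3\rho}(z)$ remains $O(\rho)$. Then insert in $B_{\rho^2}(z)$ a rotated copy of $G_i\cap B_1$, scaled by $\rho^2$. This defines $E_i$.

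After the flattening, the excess is $O(\rho)$ in balls of radius at most $\sqrt\rho$, and it has changed by $O(\rho^{d/2})$ in larger balls. The insertion changes the excess by $O(\rho^d)$ in balls of radius at least $\rho/4$. In a smaller ball which meets $B_{\rho^2}(z)$, the set $E_i$ agrees with a copy of $G_i$. Hence, for $\rho_i$ small enough,
\begin{equation}\label{eq:ei}
e_i(r)\le e_{i-1}(r)+2^{-i}\Lambda\qquad\text{for all }r>0 .
\end{equation}

The Hausdorff distance between $\partial E_i$ and $\partial E_{i-1}$ is at most $6\rho_i$. We let $\rho_i$ decrease so fast that $E_i$ converges in $L^1_{\rm loc}$ to a set $E$, and that $6\sum_{m>i}\rho_m\le\eta_i\rho_i^2$ for every $i$. By \eqref{eq:ei} and \eqref{eq:calib}, all the $E_i$ are $(\Lambda,\infty)$-minimizers. The density estimates \eqref{eq:dens} then show that $\partial E$ is the Hausdorff limit of $\partial E_i$. Thus
\begin{equation}\label{eq:haus}
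\dist_{\HH}(\partial E,\partial E_i)\le\eta_i\rho_i^2 .
\end{equation}
For fixed $e$, the integral of $1-e\cdot\nu$ over an open ball is lower semicontinuous. So \eqref{eq:ei} gives $\Exc(E,x,r)\le e_i(r)+2^{-i}\Lambda$ for every $i\ge0$. We have $e_0=0$, and $e_i(r)\to0$ as $r\to0$ by smoothness. Hence
\begin{equation}\label{eq:omega}
\omega(r)=\sup_{x\in\R^n,\ s\le r}\Exc(E,x,s)
\end{equation}
satisfies $\omega\le\Lambda$ and $\omega(0^+)=0$. By \eqref{eq:calib}, $E$ is an $\omega$-minimizer, and clearly $\Sigma(E)=\emptyset$.

Suppose that $g:U\to V$ is a bi-Lipschitz homeomorphism from an open set $U\subset\R^d$ onto a nonempty relatively open set $V\subset\partial E$. After dilating $U$, we may assume that $g$ is $L$-admissible for some $L$. Fix $q\in V$ and choose $z_i\in S_i$ with $z_i\to q$. Let $\psi_i$ be the similarity used to insert $G_i$ at $z_i$. By \eqref{eq:haus}, there is $q_i\in\partial E$ with $|q_i-\psi_i(p_i)|\le\eta_i\rho_i^2$. For large $i$ we have $q_i\in V$, and $x_i=g^{-1}(q_i)$ converges to $g^{-1}(q)\in U$. The map
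\[
\xi\mapsto\psi_i^{-1}\big(g(x_i+\rho_i^2\xi)\big)
\]
is then defined and $i$-admissible on $\overline{B'_1}$. Its value at $0$ is within distance $\eta_i$ of $p_i$. Since $E_i=\psi_i(G_i)$ in $B_{\rho_i}(z_i)$, \eqref{eq:haus} shows that its image lies within distance $\eta_i$ of $\partial G_i$. This contradicts Proposition \ref{prop:patch} (ii).
\end{proof}

\begin{remark}
The set just constructed also satisfies the multiplicative condition of \cite{AmPa}. That is, there is a rate $\tilde\omega$ with $\tilde\omega(0^+)=0$ such that $P(E,B)\le(1+\tilde\omega(r))P(F,B)$ for every ball $B$ of radius $r$ and every $F$ with $A=E\Delta F\Subset B$. This needs an argument when $B$ barely meets $\partial E$.

We may assume $P(F,B)\le P(E,B)$, so that $P(A)\le2P(E,B)$. Let $M$ be the part of $\partial^*E$ outside $\partial^*F\cap\{\nu_E=\nu_F\}$, and fix $\tau\ll1$. At almost every $y\in M$ the set $A$ has density at least $1/2$. So there is a largest radius $r_y\les\tau^{-1/n}r$ with $|A\cap B_{r_y}(y)|=\tau r_y^n$. Among these balls choose disjoint ones $B^i$, of radii $r_i$, such that the balls $5B^i$ cover almost all of $M$. The relative isoperimetric inequality gives $\sum_ir_i^d\les\tau^{-d/n}P(A)$.

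Let $\varphi_i$ be a cutoff between $5B^i$ and $6B^i$, and let the unit vector $v_i$ realize the excess of $E$ in $6B^i$. The fields $Y_m=\sum_{i\le m}v_i\,\varphi_i\prod_{l<i}(1-\varphi_l)$ satisfy $|Y_m|\le1$ and $|\Div Y_m|\le2\sum_i|\nabla\varphi_i|$. By maximality of $r_i$, we have $|A\cap6B^i|\les\tau r_i^n$. The divergence theorem and \eqref{eq:omega} now give
\begin{align*}
P(E,B)-P(F,B)&\le\limsup_m\Big(\int_M(1-Y_m\cdot\nu_E)+\int_A|\Div Y_m|\Big)\\
&\les\big(\omega(C\tau^{-1/n}r)+\tau\big)\,\tau^{-d/n}P(E,B).
\end{align*}
The infimum over $\tau$ of the factor in front of $P(E,B)$ is $O(\Lambda^{1/n})$, and it tends to zero with $r$.
\end{remark}

\end{document}
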